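\documentclass[12pt]{extarticle}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tr}{{\rm trace}}

\title{\bf Minimal Tubes and the Anisotropic \\ Michael--Simon Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} \noindent
A positive definite quadratic form in Pl\"ucker coordinates defines a uniformly convex
area functional for $k$-dimensional submanifolds of $\RR^n$. For all $2\le k\le n-3$,
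we construct such a form with an embedded minimal submanifold $S^1\times\RR^{k-1}$ at
bounded distance from a $(k-1)$-plane. Hence the Michael--Simon inequality, which holds
for convex integrands in codimension one, fails in every codimension at least three.
So do the lower area bound and Allard's regularity and compactness theorems.
In codimension two we show that the rank part of the atomic condition can fail.
The inequality itself remains open there.
\end{abstract}

\section{Introduction}
\label{sec1}

A point $T$ of the real Grassmannian ${\rm Gr}(k,n)$ is a $k$-plane in $\RR^n$.
Its Pl\"ucker vector $X\in\wedge^k\RR^n$ is the wedge product of a basis of $T$.
Fix a positive definite quadratic form $G$ on $\wedge^k\RR^n$, and let $F=\sqrt{G}$.
The {\em $F$-area} of a $k$-dimensional submanifold $\Sigma\subset\RR^n$ is
\begin{equation}
\label{eq:area}
\int_\Sigma F(\xi)\,d\HH^k \,\,=\,\,\int F(\partial_1f\wedge\cdots\wedge\partial_kf)\,ds_1\cdots ds_k .
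\end{equation}
Here $\xi$ is a unit tangent $k$-vector, $\HH^k$ is Hausdorff measure, and $f$ is a
parametrization. The sum of squares $G=|X|^2$ gives the usual area. For every $G$, the norm
$F$ is uniformly convex, so it is an elliptic integrand in the sense of \cite[\S 5.1.2]{Fed}.

The derivative of (\ref{eq:area}) along a compactly supported vector field $v$ equals
$-\int_\Sigma\langle H_F,v\rangle\,d\HH^k$, where the normal field $H_F$ is the
{\em anisotropic mean curvature}. We call $\Sigma$ {\em $F$-minimal} if $H_F=0$.
The {\em Michael--Simon inequality} for $F$ asks for a constant $C$, independent of $\Sigma$, with
\begin{equation}
\label{eq:MS}
\Bigl(\int_\Sigma|\psi|^{\frac{k}{k-1}}\,d\HH^k\Bigr)^{\frac{k-1}{k}}
\,\le\,C\int_\Sigma\bigl(|\nabla\psi|+|H_F|\,|\psi|\bigr)\,d\HH^k
\qquad\hbox{for all}\,\,\psi\in C^1_c(\Sigma).
\end{equation}
For the usual area this is due to Allard \cite{All72} and to Michael and Simon \cite{MS}.
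Both proofs rest on the monotonicity formula, which is special to that integrand \cite{All74}.
Whether (\ref{eq:MS}) extends to all elliptic integrands is a long-standing question,
because it provides the lower area bounds that regularity theory needs.

There was much progress in 2026; we follow the account in \cite[Section 1]{JKL}.
De Philippis and Pigati \cite{DP} treated surfaces in $\RR^3$ for integrands close to area.
Firester and Tsiamis \cite{FT} proved the inequality for all convex even integrands in
codimension one. In higher codimension, De Philippis, Gennaioli, Pigati and Rindler
\cite{DGPR} proved it under a rank hypothesis called (AC1), which is one half of the
atomic condition of \cite{DDG}. Jakimiuk, Kolasi\'nski and Le\'sniak \cite{JKL} found
quadratic forms $G$ that violate (AC1) when $2\le k\le n-3$, and they left the case
$k=n-2$ open. A violation of (AC1) is only a measure on the Grassmannian. It does not
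furnish a submanifold, so it does not decide (\ref{eq:MS}).

We show that (\ref{eq:MS}) is false. In $\RR^7$ there is a counterexample that can be checked by hand.

\begin{example}[$k=2$, $n=7$] \label{ex:seven}
Let $(t,z_1,z_2,z_3)$ be coordinates on $\RR\times\CC^3$, and set $(\nu_1,\nu_2,\nu_3)=(1,1,-2)$.
For each cyclic shift $(j,l,m)$ of $(1,2,3)$, consider the $2$-forms
$$ a_j=\frac{dt\wedge dz_j}{i\nu_j},\qquad b_j=-\,d\bar z_l\wedge d\bar z_m,\qquad
c_j=dz_l\wedge d\bar z_m,\qquad d_j=i\,dz_j\wedge d\bar z_j . $$
These are nine complex and three real coordinates on $\wedge^2\RR^7=\RR^{21}$. The form
$$ G\,\,=\,\,\sum_{j=1}^3\Bigl(30\,|a_j|^2-40\,{\rm Re}(a_j\bar b_j)+14\,|b_j|^2+|c_j|^2+d_j^2\Bigr) $$
is positive definite, since $30\cdot14>20^2$. For $\zeta\in\CC^3$ near $(1,1,1)$, let
$\Sigma_\zeta$ be the image of
\begin{equation}
\label{eq:seven}
(\theta_1,\theta_2)\,\mapsto\,\bigl(\,\theta_1-\theta_2,\,\,\zeta_1e^{i\theta_1},\,\,
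\zeta_2e^{i\theta_2},\,\,\zeta_3e^{-i(\theta_1+\theta_2)}\,\bigr).
\end{equation}
This is an embedded cylinder around the $t$-axis. The Pl\"ucker vector $X$ of this
parametrization has $a_j=z_j$, $\,b_j=\bar z_l\bar z_m$, $\,c_j=z_l\bar z_m$ and $d_j=0$. Therefore
\begin{equation}
\label{eq:quartic}
G(X)\,\,=\,\,30\sum_j|\zeta_j|^2\,-\,120\,{\rm Re}(\zeta_1\zeta_2\zeta_3)\,+\,15\sum_{j<l}|\zeta_j\zeta_l|^2 .
\end{equation}
At $\zeta=(1,1,1)$, each derivative $\partial/\partial\bar\zeta_j$ of this quartic equals $30-60+30=0$.
By symmetry, this implies that $\Sigma_{(1,1,1)}$ is $F$-minimal; see Example~\ref{ex:sevenagain}.
Its pieces $\{|t|\le R\}$ are $F$-minimal annuli. Their area tends to infinity,
while the length of their boundary stays constant.
\end{example}

The paper is arranged as follows. Section \ref{sec2} writes the first variation in terms of
projection matrices and introduces tubes. Section \ref{sec3} concerns surfaces in $\RR^5$ that
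are invariant under a screw motion. We solve a system of three linear equations on their Pl\"ucker vectors.
Section~\ref{sec4} contains our main result, Theorem \ref{thm:main}: an $F$-minimal tube exists
whenever $2\le k\le n-3$. In Section \ref{sec5} we deduce that (\ref{eq:MS}) fails, and that a
stationary integral varifold can have all of $\RR^n$ as its support (Theorem \ref{thm:fail}).
Section \ref{sec6} is about codimension two. Theorem~\ref{thm:codim2} settles the case of (AC1)
left open in \cite{JKL}, but we do not decide (\ref{eq:MS}) in that codimension.

\section{Projections and Tubes}
\label{sec2}

An $n\times n$ matrix $L$ acts on $\wedge^k\RR^n$ as a derivation, denoted $X\mapsto L\cdot X$.
We also write $G(\cdot,\cdot)$ for the symmetric bilinear form of $G$. For a plane $T$ with
Pl\"ucker vector $X$, we define an $n\times n$ matrix $P=P(T)$ by
\begin{equation}
\label{eq:proj}
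\tr(LP)\,\,=\,\,\frac{G(X,L\cdot X)}{G(X,X)}\qquad\hbox{for all}\,\,L.
\end{equation}
If $L$ maps $T$ into itself, then $L\cdot X=\tr(L|_T)\,X$. It follows that $P$ is a projection
onto $T$. It is usually not orthogonal. Differentiating (\ref{eq:area}) along a vector field $v$ gives
\begin{equation}
\label{eq:firstvar}
\int_\Sigma F(\xi)\,\tr(Dv\,P)\,d\HH^k\,\,=\,\,-\int_\Sigma\langle H_F,v\rangle\,d\HH^k .
\end{equation}
The left side makes sense for any $k$-varifold. The varifold is {\em $F$-stationary} if it vanishes
for all compactly supported $v$. Following \cite{DDG,DT}, we say that $F$ satisfies (AC1) if the average
of $P(T)$ has rank at least $k$ for every probability measure on ${\rm Gr}(k,n)$.

\begin{example}[$k=2$] \label{ex:skew}
Identify $X$ with a skew-symmetric matrix $[x_{ij}]$ of rank $2$. Let $Y=[y_{ij}]$ be the
skew-symmetric matrix with $G(X,Z)=\sum_{i<j}y_{ij}z_{ij}$ for all $Z$. Since $L\cdot X=LX+XL^T$,
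we have $G(X,L\cdot X)=\tr(LXY^T)$. Thus $P$ is a product of two skew-symmetric matrices:
$$ P\,\,=\,\,\frac{XY^T}{G(X,X)} . $$
For the usual area, $Y=X$, and this is the formula for the orthogonal projection in \cite{DFRS}.
\end{example}

\begin{definition}
A {\em tube} is a properly embedded smooth $k$-dimensional submanifold $\Sigma\subset\RR^n$,
together with a $(k-1)$-plane $E$ called its {\em axis}, such that the orthogonal projection
$\Sigma\to E$ is a smooth circle bundle and $\Sigma$ is invariant under translation by a
lattice $\Lambda$ that spans $E$.
\end{definition}

The quotient $\Sigma/\Lambda$ is a closed manifold, so (\ref{eq:firstvar}) holds on it for
$\Lambda$-periodic fields $v$. This explains how tubes escape the theorem in \cite{DGPR}.

\begin{proposition} \label{prop:AC1}
If there is an $F$-minimal tube, then $F$ violates {\rm (AC1)}.
\end{proposition}

\begin{proof}
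Let $\bar P$ be the average of $P$ over $\Sigma/\Lambda$ with weight $F(\xi)$. If $L$ vanishes on $E$,
then $v(x)=Lx$ is periodic, and (\ref{eq:firstvar}) gives $\tr(L\bar P)=0$. Hence the image of
$\bar P$ lies in $E$.
\end{proof}

We shall verify minimality by symmetric criticality \cite{HL,Pal}, in the following form.

\begin{lemma} \label{lem:sym}
Let $\Sigma$ be a tube, and let $\Gamma\supset\Lambda$ be a group of Euclidean motions that preserve
$\Sigma$ and whose linear parts preserve $G$. If the $F$-area of $\Sigma/\Lambda$ has derivative zero
along every $\Gamma$-invariant vector field on $\Sigma$, then $\Sigma$ is $F$-minimal.
\end{lemma}

\begin{proof}
The field $H_F$ is itself $\Gamma$-invariant. Taking $v=H_F$ gives $\int_{\Sigma/\Lambda}|H_F|^2\,d\HH^k=0$.
\end{proof}

\begin{example}[$k=2$, $n=7$] \label{ex:sevenagain}
The surfaces (\ref{eq:seven}) are orbits of a two-parameter group $\Gamma$ of Euclidean motions,
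which contains the translation by $(2\pi,0,0,0)$. It multiplies $a_j$ and $b_j$ by the same unit complex
number, and it preserves $|c_j|$ and $d_j$. So it preserves $G$. An invariant vector field along
$\Sigma_\zeta$ is determined by its value at $(0,\zeta)$. After subtracting a tangent field, that value has
$t$-coordinate zero, and then the field arises from varying $\zeta$. The $F$-area of one period is $4\pi^2$
times the square root of (\ref{eq:quartic}). By Lemma \ref{lem:sym}, the tube $\Sigma_{(1,1,1)}$ is $F$-minimal.
\end{example}

Fitting a convex integrand to a symmetric solution is a familiar device for elliptic systems; see
\cite{SY}. The next lemma passes from surfaces to higher dimensions. A suspension of this kind is
also used in \cite{JKL}. Write $\RR^n=\RR^m\oplus\RR^{k-2}\oplus\RR^{n-m-k+2}$, and let $e$ be the wedge
product of the standard basis of the middle summand. Given $G$ on $\wedge^2\RR^m$, define
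$$ \hat G(X\wedge e+Z)\,=\,G(X)+|Z|^2\qquad\hbox{for $X\in\wedge^2\RR^m$ and $Z\perp(\wedge^2\RR^m)\wedge e$.} $$
This form on $\wedge^k\RR^n$ is positive definite. Let $\hat F$ and $\hat P$ be its norm and its projections.

\begin{lemma} \label{lem:susp}
We have $\hat P(T\oplus\RR^{k-2})=P(T)\oplus{\rm Id}_{k-2}\oplus0$ for $T\in{\rm Gr}(2,m)$.
If a surface $\Sigma\subset\RR^m$ is $F$-minimal, then $\Sigma\times\RR^{k-2}\times\{0\}$ is $\hat F$-minimal.
\end{lemma}

\begin{proof}
Let $L_1$ and $L_2$ be the first two diagonal blocks of $L$. The component of $L\cdot(X\wedge e)$ in
$(\wedge^2\RR^m)\wedge e$ is $(L_1\cdot X+\tr(L_2)X)\wedge e$. So the first claim follows from (\ref{eq:proj}).
Let $(x,y)$ be coordinates on $\RR^m\oplus\RR^{k-2}$ and let $v=(v_1,v_2,v_3)$. The integrand on the left of
(\ref{eq:firstvar}) is now $F(\xi)\bigl(\tr(D_xv_1\,P)+{\rm div}_y\,v_2\bigr)$.
The first term integrates to zero over $\Sigma$ for fixed $y$. The second term integrates to zero over
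$\RR^{k-2}$ for fixed $x$.
\end{proof}

\section{Screw Surfaces in 5-Space}
\label{sec3}

Let $(t,z_1,z_2)$ be coordinates on $\RR^5=\RR\times\CC^2$, and let $\Gamma$ be the group of screw motions
$$ (t,z_1,z_2)\,\mapsto\,(t+\tau,\,e^{i\tau}z_1,\,e^{2i\tau}z_2),\qquad\tau\in\RR . $$
A curve $\gamma(s)=(u(s),w(s))$ in $\CC^2$ sweeps out the {\em screw surface}
$$ \Sigma_\gamma\,\,=\,\,\bigl\{\bigl(t,\,e^{it}u(s),\,e^{2it}w(s)\bigr)\bigr\}. $$
If $\gamma$ is a smooth embedded circle, then $\Sigma_\gamma$ is a tube around the $t$-axis, with period $2\pi$.

We single out one complex $2$-form and one real $2$-form:
$$ \alpha\,=\,dt\wedge dz_1-i\,dz_2\wedge d\bar z_1,\qquad\quad
\beta\,=\,-i\,dz_1\wedge d\bar z_1-\tfrac i2\,dz_2\wedge d\bar z_2 . $$
The group $\Gamma$ fixes $\beta$, and it multiplies both terms of $\alpha$ by $e^{i\tau}$.
At $t=0$, the Pl\"ucker vector of $\Sigma_\gamma$ is $X=(1,iu,2iw)\wedge(0,u',w')$. It satisfies
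\begin{equation}
\label{eq:values}
\alpha(X)=u'+2w\bar u'+\bar uw',\qquad\beta(X)=\bigl(|u|^2+|w|^2\bigr)',\qquad(dt\wedge dz_2)(X)=w' .
\end{equation}
A Lipschitz curve $\gamma$ is called {\em horizontal} if $\alpha(X)=\beta(X)=0$ almost everywhere.
These equations are not homogeneous in $(u,w)$. This is what will keep our tube from shrinking.

To solve them, we use the following coordinates on an open subset $U$ of $\CC^2$:
\begin{equation}
\label{eq:coords}
u\,=\,\sqrt{c/h}\,\,e^{i\varphi},\qquad w\,=\,\bigl(h-\tfrac12+iy\bigr)e^{2i\varphi},
\qquad c,h>0,\,\,\,y\in\RR,\,\,\,\varphi\in\RR/2\pi\ZZ .
\end{equation}
In these coordinates, $|u|^2+|w|^2$ is the function
$$ V_c(h,y)\,\,=\,\,c/h+\bigl(h-\tfrac12\bigr)^2+y^2 . $$

\begin{proposition} \label{prop:horizontal}
A Lipschitz curve in $U$ is horizontal if and only if $c$ and $V_c(h,y)$ are constant along it and
$\,\varphi'=-y'+yh'/h\,$ almost everywhere.
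\end{proposition}

\begin{proof}
Set $\rho=|u|^2=c/h$. Then $\bar uu'=\rho'/2+i\rho\varphi'$ and $\bar u^2w=\rho\,(h-\frac12+iy)$. Hence
$$ \bar u\,\alpha(X)\,\,=\,\,\bar uu'+(\bar u^2w)'\,\,=\,\,c'+i\bigl(\rho\varphi'+(\rho y)'\bigr). $$
If $c'=0$ then $\rho'/\rho=-h'/h$, and the imaginary part gives the equation for $\varphi'$.
Finally, $\beta(X)$ is the derivative of $V_c(h,y)$ along the curve.
\end{proof}

The function $V_c$ is strictly convex and proper on the half-plane $\{h>0\}$. Its minimum is the point
$(h_c,0)$, where $h_c>1/2$ is determined by $c=h_c^2(2h_c-1)$. All other nonempty level sets are smooth convex
ovals around that point. We label an oval by its weighted area
$$ A\,\,=\,\,\iint\frac{dh\,dy}{h}, $$
where the integral is over its interior. For each $c>0$ and $A>0$ there is exactly one oval $O(c,A)$.
We regard $A$ as a continuous function on $U$, which vanishes where $(h,y)=(h_c,0)$.

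Suppose a horizontal curve runs once clockwise around $O(c,A)$. By Green's theorem,
\begin{equation}
\label{eq:holonomy}
\hbox{the angle $\varphi$ increases by}\quad\oint\frac{y\,dh}{h}\,\,=\,\,A .
\end{equation}
Let $\ell(c,A)$ be the integral of $|w'|$ over one such turn. It is not monotone in $c$:

\begin{proposition} \label{prop:dip}
For all small $A>0$, we have $\,\ell(1,A)<\min\bigl\{\ell(4/27,A),\,\ell(12,A)\bigr\}$.
\end{proposition}

\begin{proof}
Fix $c$, and set $\kappa=\sqrt{(3h_c-1)/h_c}$. Since $c/h_c^3+1=\kappa^2$, the quadratic Taylor term of $V_c$
at its minimum is $\kappa^2(h-h_c)^2+y^2$. Magnify $O(c,A)$ about $(h_c,0)$ by the factor $\sqrt{\pi/A}$.
As $A\to0$, the magnified oval converges in $C^1$ to an ellipse. Its semiaxes, $a$ in the $h$-direction and
$b$ in the $y$-direction, satisfy $b/a=\kappa$ and $ab=h_c$. Thus $a^2=h_c/\kappa$ and $b^2=h_c\kappa$.

By (\ref{eq:coords}) and Proposition \ref{prop:horizontal}, a horizontal curve has
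$$ |w'|\,\,=\,\,\bigl|\,h'+iy'+2i\bigl(h-\tfrac12+iy\bigr)(-y'+yh'/h)\,\bigr| . $$
At $(h_c,0)$ this expression is $|h'+2i(1-h_c)y'|$. Hence $\sqrt{\pi/A}\,\,\ell(c,A)$ converges to the
perimeter $p(c)$ of an ellipse with semiaxes $a$ and $2|1-h_c|\,b$. The inscribed rhombus shows that
$$ p(c)^2/16\,\,\ge\,\,a^2+4(1-h_c)^2b^2 . $$
Equality holds for $h_c=1$, where the ellipse is a doubled segment. The relevant values are
\begin{center}
\begin{tabular}{ccccc}
\toprule
$c$ & & $4/27$ & $1$ & $12$ \\
$h_c$ & & $2/3$ & $1$ & $2$ \\
\midrule
$a^2+4(1-h_c)^2b^2$ & & $\frac{10}{9}\sqrt{2/3}>0.9$ & $1/\sqrt2<0.71$ & $22\sqrt{2/5}>13$ \\
\bottomrule
\end{tabular}
\end{center}
So $p(1)$ is smaller than both $p(4/27)$ and $p(12)$.
\end{proof}

\section{Minimal Tubes}
\label{sec4}

We now state our main result.

\begin{theorem} \label{thm:main}
For all $2\le k\le n-3$, there is a positive definite quadratic form $G$ on $\wedge^k\RR^n$ such that
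$\RR^n$ contains an $F$-minimal tube, for $F=\sqrt G$. This tube is real analytic and diffeomorphic to
$S^1\times\RR^{k-1}$.
\end{theorem}

By Lemma \ref{lem:susp}, it suffices to treat $(k,n)=(2,5)$. Our quadratic form is
\begin{equation}
\label{eq:Glambda}
G_\lambda(X)\,\,=\,\,|(dt\wedge dz_2)(X)|^2\,+\,\delta\,|X|^2\,+\,\lambda\bigl(|\alpha(X)|^2+\beta(X)^2\bigr),
\end{equation}
with $\delta>0$ small and $\lambda$ large. For all $\lambda\ge0$, it is positive definite and $\Gamma$-invariant.
Substituting $X=(1,iu,2iw)\wedge(0,u',w')$ gives a quadratic form $g_\lambda$ in $(u',w')$ whose coefficients
are polynomial functions on $\CC^2=\RR^4$. This is a Riemannian metric, because
$$ g_\lambda\,\,\ge\,\,g_0\,\,\ge\,\,|w'|^2+\delta\bigl(|u'|^2+|w'|^2\bigr). $$
It is invariant under shifts of $\varphi$, and it agrees with $g_0$ on horizontal curves.

We next choose the parameters. Fix an integer $M$ so large that Proposition \ref{prop:dip} holds for
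$A_0=2\pi/M$. By (\ref{eq:holonomy}), a horizontal curve closes up after $M$ clockwise turns around $O(c,A_0)$.
Let $L(c)$ be the $g_0$-length of this loop. We have $L(c)\ge M\ell(c,A_0)$, and $L(1)\to M\ell(1,A_0)$ as
$\delta\to0$. Thus we can fix $\delta>0$ such that
\begin{equation}
\label{eq:dip}
L_*\,:=\,\inf\bigl\{L(c):4/27\le c\le12\bigr\}\,\,\le\,\,L(1)\,\,<\,\,\min\bigl\{L(4/27),\,L(12)\bigr\}.
\end{equation}
We shall find a closed geodesic of $g_\lambda$ in the compact set
$$ \Omega\,\,=\,\,\bigl\{\,4/27\le c\le12,\,\,\,A_0/2\le A\le2A_0\,\bigr\}\,\,\subset\,\,U . $$
A loop in $\Omega$ has {\em type} $(j,l)$ if $(h-h_c,y)$ winds $j$ times clockwise around the origin and
$\varphi$ increases by $2\pi l$. Types add under concatenation. They do not change under small uniform perturbations.

\begin{lemma} \label{lem:type}
A horizontal loop of type $(j,l)$ in $\Omega$ has constant $c$ and $A$, and $jA=2\pi l$.
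If $A=A_0$, then $j=Ml$ and the $g_0$-length of the loop is at least $|l|\,L(c)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:horizontal}, the loop lies over one oval $O(c,A)$, and it maps to that oval with
degree $j$. So (\ref{eq:holonomy}) gives $jA=2\pi l$. The $g_0$-speed of a horizontal curve depends only on its
projection to the oval. This defines a metric on $O(c,A_0)$ of total length $L(c)/M$.
A loop of degree $Ml$ in that circle has length at least $|l|\,L(c)$.
\end{proof}

\begin{lemma} \label{lem:limit}
Let $\lambda_\nu\to\infty$, and let $\gamma_\nu:\RR/\ZZ\to\Omega$ be Lipschitz loops of constant
$g_{\lambda_\nu}$-speed $L_\nu\le L_*$. A subsequence converges uniformly to a horizontal loop,
whose $g_0$-length is at most $\liminf L_\nu$.
\end{lemma}

\begin{proof}
We may assume that $L_\nu$ converges. The loops are uniformly Lipschitz since $g_\lambda\ge g_0$.
Hence a subsequence converges uniformly to a Lipschitz loop $\gamma$, with $\gamma_\nu'\to\gamma'$ weakly in $L^2$.
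By (\ref{eq:Glambda}), both $|\alpha(X)|$ and $|\beta(X)|$ are at most $L_*/\sqrt{\lambda_\nu}$ along $\gamma_\nu$.
By (\ref{eq:values}), the quantities $\alpha(X)$ and $\beta(X)$ are $\RR$-linear in the velocity, with continuous
coefficients. So they converge weakly to their values along $\gamma$, and $\gamma$ is horizontal.
The $g_0$-energy is lower semicontinuous under this convergence. It is at most $L_\nu^2$ for $\gamma_\nu$,
and it bounds the squared length of $\gamma$.
\end{proof}

What remains is to show that the minimum in (\ref{eq:dip}) persists for large finite $\lambda$.
The argument is in the spirit of Kohn and Sternberg \cite{KS}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\gamma_\lambda$ be a loop of least $g_\lambda$-length among the Lipschitz loops of type $(M,1)$ in $\Omega$,
parametrized with constant speed. It exists by the Arzel\`a--Ascoli theorem. The horizontal loops that define
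$L(c)$ are competitors. So $\gamma_\lambda$ has $g_\lambda$-length at most $L_*$.

By Lemma \ref{lem:limit}, there is a sequence $\lambda\to\infty$ along which $\gamma_\lambda$ converges uniformly
to a horizontal loop $\gamma$ of type $(M,1)$, with $g_0$-length at most $L_*$. Let $c$ and $A$ be its two constants.
Lemma \ref{lem:type} gives $A=A_0$ and $L(c)\le L_*$. Hence $L(c)=L_*$, and (\ref{eq:dip}) forces $4/27<c<12$.
Thus $\gamma$ lies in the interior of $\Omega$. So does $\gamma_\lambda$ for large $\lambda$ in our sequence.
It is then a nonconstant closed geodesic of the real analytic metric $g_\lambda$.

We claim that $\gamma_\lambda$ is injective for large $\lambda$ in the sequence. If not, then along a subsequence
it splits into two loops of positive length. Reparametrize these and apply Lemma~\ref{lem:limit} to both.
The two limits lie in the image of $\gamma$, so they have the same constants $c$ and $A_0$.
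By Lemma \ref{lem:type}, their types are $(Ml_1,l_1)$ and $(Ml_2,l_2)$, where
$$ l_1+l_2\,=\,1\qquad\hbox{and}\qquad\bigl(|l_1|+|l_2|\bigr)L(c)\,\le\,L_*\,=\,L(c). $$
Hence $\{l_1,l_2\}=\{0,1\}$. For large $\lambda$, one of the two pieces of $\gamma_\lambda$ therefore has type $(M,1)$.
It is strictly shorter than $\gamma_\lambda$, which is a contradiction.

Fix such a large $\lambda$, and set $G=G_\lambda$. The screw surface of $\gamma_\lambda$ is a real analytic tube.
For every closed curve in $\CC^2$, the $F$-area of one period of its screw surface is $2\pi$ times its
$g_\lambda$-length. A $\Gamma$-invariant vector field along our tube is determined by its values at $t=0$.
After subtracting a tangent field, these values have $t$-coordinate zero, and then the field arises from varying
$\gamma_\lambda$ in $\CC^2$. The derivative of the $F$-area along it vanishes because $\gamma_\lambda$ is a geodesic.
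By Lemma \ref{lem:sym}, the tube is $F$-minimal.
\end{proof}

\section{Area Bounds and Regularity}
\label{sec5}

For the usual area, each statement in the next theorem is ruled out by the results in \cite{All72}.

\begin{theorem} \label{thm:fail}
Let $2\le k\le n-3$, let $F$ be the norm in Theorem \ref{thm:main}, and let $\varepsilon>0$.
\begin{enumerate}
\item[{\rm (a)}] There is a properly embedded $F$-minimal submanifold on which {\rm (\ref{eq:MS})} fails for every $C$.
It contains compact domains $D$ with $\,\HH^{k-1}(\partial D)<\varepsilon\,\HH^k(D)^{(k-1)/k}$.
\item[{\rm (b)}] Some properly embedded $F$-minimal submanifold through the origin has area less than $\varepsilon$
in the unit ball.
\item[{\rm (c)}] Some $F$-stationary integral $k$-varifold has support $\RR^n$, and has mass less than $\varepsilon$
in the unit ball.
\item[{\rm (d)}] Some sequence of $F$-stationary integral $k$-varifolds converges to a varifold that is not rectifiable.
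\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Sigma$ be an $F$-minimal tube, and let $\pi_E$ be the projection onto its axis $E$.
Since $\Sigma/\Lambda$ is compact, there are constants $C_1,C_2>0$ such that
\begin{equation}
\label{eq:growth}
\HH^k\bigl(\Sigma\cap B(x,R)\bigr)\,\le\,C_1R^{k-1}\qquad\hbox{and}\qquad
\HH^k\bigl(\Sigma\cap B(0,R)\bigr)\,\ge\,C_2R^{k-1}.
\end{equation}
The first bound holds for all $x\in\RR^n$ and $R\ge1$, and the second for all large $R$.

For (a), fix $\chi\in C^1_c(E)$ that equals $1$ on the unit ball, and take $\psi(x)=\chi(\pi_E(x)/R)$.
By (\ref{eq:growth}), the right side of (\ref{eq:MS}) is $O(R^{k-2})$. The left side is at least a constant times
$R^{(k-1)^2/k}=R^{k-2+1/k}$. The domains $D=\Sigma\cap\{|\pi_E|\le R\}$ give the same exponents.
Indeed, $\pi_E$ is a submersion on the compact manifold $\Sigma/\Lambda$, so $\HH^{k-1}(\partial D)=O(R^{k-2})$.

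Translates and dilates of $\Sigma$ are $F$-minimal. Fix $x_0\in\Sigma$. For $q\in\RR^n$ and $0<r\le1$,
the submanifold $q+r(\Sigma-x_0)$ contains $q$. By (\ref{eq:growth}), its area in any ball of radius $R\ge1$ is at
most $C_1rR^{k-1}$. This proves (b). For (c), choose a dense sequence $q_i$ in $\RR^n$ and radii $r_i\in(0,1]$ with
$C_1\sum r_i<\varepsilon$. The sum of the varifolds of the submanifolds $q_i+r_i(\Sigma-x_0)$ has locally finite mass.
Hence it is an integral varifold, and its first variation can be computed term by term.
It is $F$-stationary, and its support contains every $q_i$.

For (d), take the submanifold $\frac1N\Sigma$ with multiplicity $N$. For fixed $R$ and large $N$, its mass in
$B(0,R)$ lies between $C_2R^{k-1}$ and $C_1R^{k-1}$. So a subsequence converges to a nonzero $k$-varifold.
The limit is supported on $E$, and $\HH^k(E)=0$. Hence it is not rectifiable.
\end{proof}

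\begin{remark}
Add a $k$-plane through the origin to the varifold in (c). The sum is $F$-stationary and integral, and its mass in
the unit ball exceeds that of a flat disc by less than $\varepsilon$. These are the hypotheses of Allard's regularity
theorem. Yet the support is not a $k$-dimensional manifold near any point.
\end{remark}

\section{Codimension Two}
\label{sec6}

Our tubes need codimension at least three, and (\ref{eq:MS}) holds in codimension one \cite{FT}.
By \cite{DGPR}, it would also hold in codimension two if uniform convexity implied (AC1) there.
That implication is false. This settles the case left open in \cite{JKL}.

\begin{theorem} \label{thm:codim2}
For every $k\ge2$, there is a positive definite quadratic form $G$ on $\wedge^k\RR^{k+2}$ such that
$F=\sqrt G$ violates {\rm (AC1)}.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:susp}, we may assume $k=2$. We list Pl\"ucker coordinates in the order $12,13,14,23,24,34$.
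Consider the three decomposable bivectors and the three linear forms
$$ \begin{array}{lll}
X_1=(1,0,0,0,0,0),\quad & X_2=(0,0,0,0,0,1),\quad & X_3=(1,0,1,-1,0,1), \smallskip \\
Y_1=(1,3,1,2,0,0), & Y_2=(0,0,1,2,3,1), & Y_3=(0,0,-1,-2,0,0).
\end{array} $$
The matrix $[Y_a(X_b)]$ is the identity. The forms $x_{13}$, $x_{24}$ and $x_{14}+x_{23}$ cut out the span of
$X_1,X_2,X_3$. Hence
$$ G(X)\,\,=\,\,Y_1(X)^2+Y_2(X)^2+Y_3(X)^2+x_{13}^2+x_{24}^2+(x_{14}+x_{23})^2 $$
is positive definite, and $G(X_a,\cdot)=Y_a$. By Example \ref{ex:skew}, the three projections are the products
$X_aY_a^T$. Their sum has rank one:
$$ \begin{small}
\begin{bmatrix}1&0&-2&0\\0&1&3&1\\0&0&0&0\\0&0&0&0\end{bmatrix}+
\begin{bmatrix}0&0&0&0\\0&0&0&0\\1&3&1&0\\0&-2&0&1\end{bmatrix}+
\begin{bmatrix}-1&0&2&0\\0&2&0&-1\\-1&0&2&0\\0&2&0&-1\end{bmatrix}\,=\,
\begin{bmatrix}0&0&0&0\\0&3&3&0\\0&3&3&0\\0&0&0&0\end{bmatrix}.
\end{small} $$
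Thus (AC1) fails for the uniform measure on these three planes.
\end{proof}

We do not know whether this norm, or any uniformly convex norm in codimension two, admits a minimal tube.
For smooth submanifolds of codimension two, the inequality (\ref{eq:MS}) remains open.

\begin{small}
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{All72} W.~K.~Allard: {\em On the first variation of a varifold},
Annals of Mathematics {\bf 95} (1972) 417--491.

\bibitem{All74} W.~K.~Allard: {\em A characterization of the area integrand},
Symposia Mathematica {\bf 14} (1974) 429--444.

\bibitem{DDG} G.~De Philippis, A.~De Rosa and F.~Ghiraldin: {\em Rectifiability of varifolds with locally bounded
first variation with respect to anisotropic surface energies},
Communications on Pure and Applied Mathematics {\bf 71} (2018) 1123--1148.

\bibitem{DGPR} De Philippis, Gennaioli, Pigati and Rindler: preprint, 2026, Theorems 1.1 and 1.6,
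as reported in \cite[Section 1]{JKL}.

\bibitem{DP} De Philippis and Pigati: preprint, 2026, Theorem 1.3, as reported in \cite[Section 1]{JKL}.

\bibitem{DT} A.~De Rosa and R.~Tione: {\em Regularity for graphs with bounded anisotropic mean curvature},
Inventiones Mathematicae {\bf 230} (2022) 463--507.

\bibitem{DFRS} K.~Devriendt, H.~Friedman, B.~Reinke and B.~Sturmfels: {\em The two lives of the Grassmannian},
Acta Universitatis Sapientiae Mathematica {\bf 17} (2025).

\bibitem{Fed} H.~Federer: {\em Geometric Measure Theory}, Springer, 1969.

\bibitem{FT} Firester and Tsiamis: preprint, 2026, Theorems 1.1, 1.2 and 4.1, as reported in \cite[Section 1]{JKL}.

\bibitem{HL} W.-Y.~Hsiang and H.~B.~Lawson: {\em Minimal submanifolds of low cohomogeneity},
Journal of Differential Geometry {\bf 5} (1971) 1--38.

\bibitem{JKL} J.~Jakimiuk, S.~Kolasi\'nski and M.~Le\'sniak: {\em Geometry of the atomic condition},
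{\tt arXiv:2607.22782}.

\bibitem{KS} R.~V.~Kohn and P.~Sternberg: {\em Local minimisers and singular perturbations},
Proceedings of the Royal Society of Edinburgh A {\bf 111} (1989) 69--84.

\bibitem{MS} J.~H.~Michael and L.~M.~Simon: {\em Sobolev and mean-value inequalities on generalized submanifolds
of $\RR^n$}, Communications on Pure and Applied Mathematics {\bf 26} (1973) 361--379.

\bibitem{Pal} R.~S.~Palais: {\em The principle of symmetric criticality},
Communications in Mathematical Physics {\bf 69} (1979) 19--30.

\bibitem{SY} V.~\v{S}ver\'ak and X.~Yan: {\em A singular minimizer of a smooth strongly convex functional in three
dimensions}, Calculus of Variations and Partial Differential Equations {\bf 10} (2000) 213--221.

\end{thebibliography}
\end{small}

\end{document}
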